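\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\def\BC{\mathbb{C}}
\def\BQ{\mathbb{Q}}
\def\BR{\mathbb{R}}
\def\BZ{\mathbb{Z}}
\def\sA{\mathsf{A}}
\def\sC{\mathsf{C}}
\def\sE{\mathsf{E}}
\def\sF{\mathsf{F}}
\def\sH{\mathsf{H}}
\def\sP{\mathsf{P}}
\def\sT{\mathsf{T}}
\def\sU{\mathsf{U}}
\def\sV{\mathsf{V}}
\def\sW{\mathsf{W}}
\def\eps{\varepsilon}
\def\add{\operatorname{add}}
\def\coh{\operatorname{coh}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\Stab{\operatorname{Stab}^{\dagger}}
\def\Tw{\operatorname{Tw}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\setlength{\parindent}{0pt}
\setlength{\parskip}{7pt}

\title[t-structures on K3 surfaces]{Sparseness of t-structures on K3
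surfaces of Picard rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sT$ be the bounded derived category of a complex projective K3
surface of Picard rank one. We describe all t-structures in $\sT$,
with no finiteness or numerical assumption.

Each bounded t-structure is obtained by two tilts from the heart of a
Bridgeland stability condition. Each of the other non-trivial
t-structures is generated or cogenerated by a single spherical object.
In particular, all bounded t-structures are connected by tilts, and up
to autoequivalence they lie within a universal distance of the
standard one.

We also prove a counterpart for abelian surfaces of any Picard rank.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a complex projective K3 surface of Picard rank one and let
$\sT = \mathsf{D}^{\rm b}(\coh X)$. Write $\Stab$ for Bridgeland's
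distinguished component of the space of stability conditions
$\sigma = (Z,\sP)$ on $\sT$, and $\langle - \rangle$ for closure under
extensions. The main result is the following.

{\bf Theorem A. }
{\em The non-trivial t-structures $(\sU,\sV)$ in $\sT$ form three
disjoint classes.
\begin{enumerate}
\item The bounded t-structures. They are precisely those obtained by
two successive tilts from a noetherian heart $\sP(0,1]$ with
$(Z,\sP) \in \Stab$.
\item For each spherical object $S$, one t-structure with
$\sU = \langle\, S[i] \mid i \geq 0 \,\rangle$.
\item For each spherical object $S$, one t-structure with
$\sV = \langle\, S[i] \mid i \leq 0 \,\rangle$.
\end{enumerate}
If the heart contains rigid objects $R_1$, $R_2$ with
$\chi(R_1,R_2) < 0$, then it is a single tilt of the heart of a
stability condition. There are no non-trivial co-t-structures in
$\sT$.}

{\bf Corollary B. }
{\em Any two bounded t-structures in $\sT$ are connected by a finite
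chain of tilts. Each bounded heart is mapped by some autoequivalence
into the complexes with cohomology sheaves in degrees $-4,\ldots,0$.}

On an abelian surface there are no spherical objects, and a much
shorter argument gives the following.

{\bf Theorem C. }
{\em Let $(\sU,\sV)$ be a non-trivial t-structure in the bounded
derived category of a complex abelian surface. For every
$(Z,\sP) \in \Stab$ there is $a \in \BR$ with
$\sP(>a+1) \subseteq \sU \subseteq \sP(\geq a)$. In particular the
t-structure is bounded.}

Two questions are not settled here. One is whether a single tilt
always suffices in Theorem A(i). The other is what happens for K3
surfaces of higher Picard rank, to which the proof does not apply.

Sections \ref{sec:basic} to \ref{sec:t} provide the tools, and the
three results are proved in Section \ref{sec:proof}. The rest of the
introduction explains the terminology and the relation to earlier work.

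\subsection{t-structures and tilts}

A t-structure is a pair $(\sU,\sV)$ of full additive subcategories,
closed under summands, such that $\sU[1] \subseteq \sU$,
$\Hom(\sU,\sV) = 0$, and each object $C$ lies in a triangle
$C_{\sU} \to C \to C_{\sV}$ with outer terms in $\sU$ and $\sV$.
Replacing the first condition by $\sU[-1] \subseteq \sU$ defines a
co-t-structure. Either is trivial if $\sU = 0$ or $\sV = 0$. The heart
of a t-structure is $\sH = \sU \cap \sV[1]$, and the t-structure is
bounded if the shifts of $\sH$ generate $\sT$ under extensions.

A torsion class $\sC \subseteq \sH$ gives a new t-structure with left
half $\{\, E \in \sU \mid H^0E \in \sC \,\}$. This is the tilt of
Happel, Reiten, and Smal\o\ \cite{HRS}. We allow $\sC = 0$ and
$\sC = \sH$.

Write $\Hom^i(E,F) = \Hom(E,F[i])$. An object $E$ is rigid if
$\Hom^1(E,E) = 0$; negative self-extensions are permitted. It is
spherical if $\Hom^*(E,E)$ is $\BC$ in degrees $0$ and $2$ and zero
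elsewhere.

\subsection{Earlier work}

Holm, J\o rgensen, and Yang \cite{HJY} determined the t-structures and
co-t-structures in the category generated by one $w$-spherical object;
they attribute the case $w=2$ to Ng. Theorem A solves the same problem
for $\sT$, and shows that the canonical t-structure for $w = 2$
accounts for all the unbounded t-structures in $\sT$ apart from the
trivial ones. Related classifications are known for curves of genus at
most one \cite{GKR} and for Dynkin configurations of spherical objects
\cite{HW}.

For K3 surfaces, the closest results concern stability conditions.
Bayer and Bridgeland \cite{BB} proved that in Picard rank one, $\Stab$
is contractible and preserved by all autoequivalences. Ouchi \cite{O}
proved that in any rank, autoequivalences act transitively on the
components of the stability manifold. Contractibility of $\Stab$ in
any rank is announced in \cite{FLL}. These results do not apply to a
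general t-structure, which comes with no central charge.

\subsection{The method}

From \cite{BB} we take the use of the two cones of negative Mukai
vectors, and the idea of moving $\sigma$ so that the extreme phases of
an object approach each other. Here this must be done for all rigid
objects of $\sU$ and $\sV$ at once. The extreme phases are then no
longer attained, and Lemma \ref{lem:cross} deals with this.
Unbounded t-structures need a separate argument, whose main step is to
find a spherical object in the heart. Shortening complexes by
spherical twists, as in Lemma \ref{lem:twist}, goes back to \cite{IU}
and \cite{HW}.

\section{Basic properties of $\sT$}
\label{sec:basic}

This section collects known facts and fixes notation.

\begin{Remark}
\label{rmk:sign}
Serre duality says $\Hom^i(E,F) \cong \Hom^{2-i}(F,E)^*$. The Mukai
vector $v(E)$ lies in an even lattice $N$ of signature $(2,1)$, and
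$\chi(E,F) = -(v(E),v(F))$. A root is an element $\delta \in N$ with
$\delta^2 = -2$.

The vectors of negative square in $N_{\BR}$ form two opposite convex
cones. Label them by a {\em sign} $\eps = \pm 1$; we are free to
interchange the labels. If $u^2 < 0$ and $v^2 < 0$, then
\begin{equation}
\label{equ:CS}
  (u,v)^2 \geq u^2v^2, \qquad
  (u,v) < 0 \;\Leftrightarrow\; \eps(u) = \eps(v).
\end{equation}
A non-zero rigid object $A$ in the heart of a t-structure has
$v(A)^2 = -2\dim\End(A) < 0$, so it has a sign $\eps(A)$. For two such
objects, $\chi \geq 0$ implies that the signs are equal, and
$\chi \leq 0$ implies that they are opposite.
\end{Remark}

The next result is Mukai's lemma \cite{M}, in the form given in
\cite[sec.\ 2]{HMS} and \cite[sec.\ 2]{BB}. It holds on abelian
surfaces too.

\begin{Lemma}
\label{lem:Mukai}
If $A \to E \to B$ is a triangle with $\Hom^{\leq 0}(A,B) = 0$, then
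\[
  \dim\Hom^1(A,A) + \dim\Hom^1(B,B) \leq \dim\Hom^1(E,E).
\]
If $E$ is rigid, then so are its truncations and cohomology objects
for any t-structure, and its Harder--Narasimhan factors. Its stable
factors are spherical.
\end{Lemma}

\begin{Remark}
A spherical object $S$ defines an autoequivalence $\Tw_S$, see
\cite{ST}, with triangles
\[
  \Hom^*(S,E) \otimes S \to E \to \Tw_S E, \qquad
  \Tw_S^{-1}E \to E \to \Hom^*(E,S)^* \otimes S.
\]
We have $\Tw_S S = S[-1]$. On $N$, the twist acts by the reflection
$v \mapsto v + (v,v(S))v(S)$, which reverses signs.
\end{Remark}

For a stability condition $\sigma$ and $E \neq 0$, let $A_\sigma E$
and $B_\sigma E$ be the Harder--Narasimhan factors of lowest and
highest phase, and let $\phi^-_\sigma(E)$ and $\phi^+_\sigma(E)$ be
their phases. Set $\phi^{\pm}(0) = \mp\infty$ and
$d(\sigma,\tau) = \sup_{E \neq 0}
|\phi^{\pm}_\sigma(E) - \phi^{\pm}_\tau(E)|$.

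\begin{Proposition}
\label{pro:facts}
\begin{enumerate}
\item The map $\sigma \mapsto Z$ makes $\Stab$ a covering of a
component of the open set of maps $Z : N_{\BR} \to \BC$ whose kernel is
a negative line containing no root \cite[thm.\ 1.1]{B3}.
\item The distance $d$ is finite and continuous on $\Stab$, and
locally Lipschitz along smooth paths \cite[secs.\ 7, 8]{B2}.
\item Call $\sigma$ geometric if the skyscraper sheaves are stable of
the same phase. If this phase is $1$, then $\sP(0,1]$ is a tilt of
$\coh X$. Each point of $\Stab$ is mapped by an autoequivalence into
the closure of the geometric locus \cite[secs.\ 10, 13]{B3}.
\item For $\sigma \in \Stab$, each root is the Mukai vector of a
$\sigma$-semistable spherical object. This follows from
\cite[thm.\ 6.8]{BM}, applied in a chamber whose closure contains
$\sigma$.
\item If $Z(N) \subseteq \BQ + i\BQ$, then $\sP(0,1]$ is noetherian
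\cite[prop.\ 5.0.1]{AP}.
\item If $E \in \sP_\sigma(\phi)$ and $\tau$ is close enough to
$\sigma$, then the Harder--Narasimhan filtration of $E$ for $\tau$ is
a filtration in the abelian category $\sP_\sigma(\phi)$
\cite[sec.\ 2]{BB}.
\end{enumerate}
\end{Proposition}

\begin{Definition}
\label{def:geodesic}
Call $\sigma$ {\em normalised} if $v^2 = |Z(v)|^2 - \theta(v)^2$ for a
real linear form $\theta$. We choose $\theta$ to have sign $\eps(v)$
when $v^2 < 0$. The action of
$\widetilde{\operatorname{GL}}{}^+_2(\BR)$ normalises any
$\sigma \in \Stab$. It relabels phases by an increasing bijection which
commutes with adding $1$. We can also rotate $\sigma$, that is, add a
constant to all phases.

Let $\sigma$ be normalised, let $m \in \BR$, and write
$e^{-i\pi m}Z = x + iy$. Set
\[
  Z_s = e^{i\pi m}(x\cosh s + \theta\sinh s + iy), \qquad
  \theta_s = \theta\cosh s + x\sinh s.
\]
By Proposition \ref{pro:facts}(i), this lifts to a path $\sigma_s$ of
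normalised stability conditions, the {\em geodesic in direction $m$}.
It exists for small $|s|$, and for all $s$ if $y$ vanishes on no root.

Call a stability condition {\em generic} if its central charge maps any
two linearly independent elements of $N$ to $\BR$-independent numbers.
The kernels of the $Z_s$ are distinct lines in the plane $y = 0$. For
all but countably many $m$ this plane is irrational, and then
$\sigma_s$ is generic for all but countably many $s$.
\end{Definition}

\begin{Lemma}
\label{lem:speed}
Let $E \neq 0$ be rigid. Along a geodesic, $\phi^-_s(E)$ is locally
Lipschitz in $s$. Where it is differentiable, its derivative is
\[
  \frac{1}{\pi}\,\eps(A)\,\lambda_s(A)\sin\pi\big(m - \phi_s(A)\big),
  \qquad
  \lambda_s(A) = \sqrt{1 - \frac{v(A)^2}{|Z_s(A)|^2}} > 1,
\]
with $A = A_{\sigma_s}E$. The same holds for $\phi^+_s(E)$ with
$B_{\sigma_s}E$.
\end{Lemma}

\begin{proof}
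The first claim is Proposition \ref{pro:facts}(ii). For $t$ near $s$ we
have $\phi^-_t(E) = \phi^-_t(A) \leq \frac1\pi\arg Z_t(A)$, with
equality at $t = s$. So the two sides have the same derivative at $s$.
Now use $\frac{d}{ds}Z_s = e^{i\pi m}\theta_s$. The case of $\phi^+$
is dual.
\end{proof}

\begin{Remark}
\label{rmk:dense}
Let $\sigma$ be normalised. Only finitely many roots have $|Z(\delta)|$
below a given bound. For a semistable object $A$, set
$t_A = \theta(A)/|Z(A)|$. If $A$, $C$ are semistable of phases
$\alpha$, $\gamma$, then
\begin{equation}
\label{equ:pairing}
  -\chi(A,C) = |Z(A)||Z(C)|\big(\cos\pi(\gamma-\alpha) - t_At_C\big).
\end{equation}
The arithmetic group $\operatorname{O}(N)$ acts on the hyperbolic plane
with finite covolume, so the orbit of $v(\mathcal{O}_X)$ accumulates at
every boundary point. By Proposition \ref{pro:facts}(iv), each point of
$\BR \times \{\pm 1\}$ is therefore a limit of pairs $(\gamma,t_C)$
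with $C$ semistable and spherical of phase $\gamma$.
\end{Remark}

\section{Morphisms in $\sT$}
\label{sec:morphisms}

This section turns the vanishing of $\Hom$ spaces into information
about signs.

\begin{Lemma}
\label{lem:Ext1}
For any bounded t-structure, $\Hom^1(H^lE,H^mF)$ is a subquotient of
$\Hom^{m-l+1}(E,F)$.
\end{Lemma}

\begin{proof}
Consider the standard spectral sequence
\[
  E_2^{pq} = \bigoplus_l \Hom^p(H^lE,H^{l+q}F)
  \;\Rightarrow\; \Hom^{p+q}(E,F).
\]
By Serre duality it is concentrated in $0 \leq p \leq 2$, so no
differential meets the column $p = 1$.
\end{proof}

\begin{Lemma}
\label{lem:basic}
Fix a stability condition. Suppose that $\Hom(E,F) = 0$, and that
$E' \to E \to A$ and $B \to F \to F'$ are triangles with
\[
  \phi^+(F) < \phi^-(E') + 1, \qquad \phi^+(F') < \phi^-(A) + 1.
\]
Then $\Hom(A,B) = 0$. If also $\phi^+(A) < \phi^-(B)$ and
$\phi^+(B) < \phi^-(A) + 2$, then $\chi(A,B) \leq 0$.

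In particular, $\chi(A_\sigma E,B_\sigma F) \leq 0$ when
$\Hom(E,F) = 0$ and $0 < \phi^+(F) - \phi^-(E) \leq 1$.
\end{Lemma}

\begin{proof}
We have $\Hom(A,F'[-1]) = \Hom(E'[1],F) = 0$, so the maps
$\Hom(A,B) \to \Hom(A,F) \to \Hom(E,F)$ are injective. Under the extra
conditions, $\Hom^i(A,B)$ vanishes for $i \leq -2$ by comparing phases,
and for $i \geq 2$ by Serre duality. So only odd degrees contribute to
$\chi(A,B)$.
\end{proof}

\begin{Lemma}
\label{lem:sign}
Let $E$, $F$ be non-zero rigid objects with $\Hom^{\leq 0}(E,F) = 0$.
Let $k \geq 0$ be an integer, let $\eta \geq 0$, and suppose
\[
  k + 4\eta < \phi^+_\sigma(F) - \phi^-_\sigma(E) < k + 1 - 4\eta.
\]
If $\tau$ and $\tau'$ are within distance $\eta$ of $\sigma$, then
$A_\tau E$ and $(B_{\tau'}F)[-k]$ have opposite signs.
\end{Lemma}

\begin{proof}
Replace $F$ by $F[-k]$, and put $\alpha = \phi^-_\sigma(E)$,
$\beta = \phi^+_\sigma(F)$. The $\sigma$-phases of $A = A_\tau E$ are
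within $2\eta$ of $\alpha$, and those of $B = B_{\tau'}F$ are within
$2\eta$ of $\beta$. The complementary terms $E'$, $F'$ satisfy
$\phi^-_\sigma(E') \geq \alpha - 2\eta$ and
$\phi^+_\sigma(F') \leq \beta + 2\eta$. Lemma \ref{lem:basic} gives
$\chi(A,B) \leq 0$, and Remark \ref{rmk:sign} applies.
\end{proof}

\section{Orthogonal pairs}
\label{sec:pairs}

\begin{Definition}
An {\em orthogonal pair} $(\sE,\sF)$ consists of two non-empty classes
of non-zero rigid objects with $\Hom^{\leq 0}(\sE,\sF) = 0$, such that
\[
  a(\sigma) = \inf_{E \in \sE}\phi^-_\sigma(E), \qquad
  b(\sigma) = \sup_{F \in \sF}\phi^+_\sigma(F)
\]
are finite on $\Stab$. Its {\em overlap} is the continuous function
$w = b - a$. Call $E \in \sE$ {\em $\eta$-extremal} at $\sigma$ if
$\phi^-_\sigma(E) < a(\sigma) + \eta$, and similarly for $F \in \sF$.
\end{Definition}

Autoequivalences have finite cohomological amplitude, so they map
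orthogonal pairs to orthogonal pairs. Normalising $\sigma$ changes
neither $\lfloor w \rfloor$ nor whether $w$ is an integer.

\begin{Remark}
\label{rmk:extremal}
If $d(\sigma,\tau) < \eta/3$, then objects which are
$\eta/3$-extremal at $\tau$ are $\eta$-extremal at $\sigma$. So near
$\sigma$, the functions $a$ and $b$ can be computed from the objects
which are $\eta$-extremal at $\sigma$. Uniform bounds for the
derivatives in Lemma \ref{lem:speed}, valid for these objects, are
therefore bounds for the difference quotients of $a$ and $b$.

Suppose $k < w(\sigma) < k+1$ for an integer $k \geq 0$. If $\eta$ is
small, then Lemma \ref{lem:sign} applies to all $\eta$-extremal $E$ and
$F$. Hence there is a sign $\eps_\sigma$ such that, for all these
objects and all $\tau$ within distance $\eta$ of $\sigma$,
\[
  \eps(A_\tau E) = \eps_\sigma, \qquad
  \eps\big((B_\tau F)[-k]\big) = -\eps_\sigma.
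\]
The sign $\eps_\sigma$ is locally constant in $\sigma$.
\end{Remark}

\begin{Lemma}
\label{lem:flow}
If $k < w(\sigma) < k+1$ for an integer $k \geq 0$, then $w(\tau) = k$
for some $\tau \in \Stab$.
\end{Lemma}

\begin{proof}
Normalise $\sigma$ and label the signs so that $\eps_\sigma = 1$. Put
$b' = b - k - 1$, so that $0 < a - b' < 1$. Rotate $\sigma$ so that
$b' < 0 < a$ and $\Im Z$ vanishes on no root. The geodesic in direction
$1$ then exists for all $s$.

Consider the maximal interval $[0,s_1)$ on which $b' < 0 < a$ and
$a - b' < 1$. There $\eps_{\sigma_s} = 1$, so $A_{\sigma_s}E$ and
$(B_{\sigma_s}F)[-k-1]$ have sign $1$ for sufficiently extremal $E$ and
$F$. By Lemma \ref{lem:speed}, almost everywhere on this interval,
\[
  \pi\frac{da}{ds} \geq \sin\pi a > 0, \qquad
  \pi\frac{db'}{ds} \leq \sin\pi b' < 0.
\]
Thus $a$ stays in the compact subset $[a(\sigma),1+b'(\sigma)]$ of
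$(0,1)$, and $da/ds$ is bounded below by a positive constant. So $s_1$
is finite and $a - b' = 1$ at $s_1$. This says $w(\sigma_{s_1}) = k$.
\end{proof}

Now let $w(\sigma) = n \geq 0$ be an integer, and rotate $\sigma$ so
that $a = 0$ and $b = n$. A {\em bottom} is an object $A_\sigma E$ of
phase $0$ with $E \in \sE$. A {\em top} is an object
$(B_\sigma F)[-n]$ of phase $0$ with $F \in \sF$.

Suppose that both bottoms and tops exist. By Lemma \ref{lem:basic},
there is no non-zero morphism from a bottom to a top. Non-isomorphic
simple spherical objects of $\sP(0)$ have $\chi \leq 0$, hence opposite
signs, so there are at most two of them. It follows that there are
exactly two, $S_1$ and $S_2$, numbered so that $S_1$ is the only simple
quotient of any bottom and $S_2$ is the only simple subobject of any
top. Consider the following condition in $\sP(0)$.
\begin{equation}
\label{equ:star}
\begin{minipage}{0.8\textwidth}
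Some bottom has a rigid quotient of sign $\eps(S_2)$, or some top has a
rigid subobject of sign $\eps(S_1)$.
\end{minipage}
\end{equation}

\begin{Lemma}
\label{lem:twist}
Suppose that both bottoms and tops exist.
\begin{enumerate}
\item If $n \geq 1$, then \eqref{equ:star} holds.
\item If \eqref{equ:star} holds, then there is an autoequivalence
$\Phi$ such that $\Phi\sE \subseteq \sP(\geq 0)$ and
$\Phi\sF \subseteq \sP(\leq n)$, and at least one of
$\Phi\sE \subseteq \sP(>0)$ and $\Phi\sF \subseteq \sP(<n)$ holds.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $A$ be a bottom and $B$ a top, coming from $E$ and $F$. Lemma
\ref{lem:basic} for $E$ and $F[1-n]$ gives $\chi(A,B[1]) \leq 0$. So
$\eps(A) = \eps(B)$, and either $A$ or $B$ itself satisfies
\eqref{equ:star}.

(ii) The two alternatives are dual, so assume the first. It provides a
non-zero rigid object $Q \in \sP(0)$ with
\[
  \eps(Q) = \eps(S_2), \qquad \Hom(Q,\sF[-n]) = 0.
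\]
We use only these properties of $Q$, and argue by induction on its
length in $\sP(0)$.

Put $S = S_2$. This is a simple object of the heart $\sP[0,1)$, and we
take cohomology in that heart. There are two observations.

First, let $Y \in \sP(\geq 0)$ satisfy $\Hom(Y,S) = 0$. Then
$\Hom^{\geq 2}(S,Y) = 0$ by Serre duality, so
$\Tw_SY \in \sP(\geq 0)$.

Secondly, let $Y \in \sP(\leq 0)$. Then
$\Hom(S,Y) \otimes S \to H^0Y$ is injective. So $\Tw_SY$ has no
negative cohomology, and $H^0\Tw_SY$ is an extension of a sum of copies
of $S$ by a quotient of $H^0Y$. Hence $\Tw_SY \in \sP(\leq 0)$.
Moreover, $\Hom(S,\Tw_SY) = \Hom(S[1],Y) = 0$.

We have $\Hom(\sE,S) = 0$ and $\Hom(Q,S) = 0$ because $S$ embeds in a
top. Therefore $\Tw_S\sE \subseteq \sP(\geq 0)$,
$\Tw_S\sF \subseteq \sP(\leq n)$, and $\Tw_SQ \in \sP(0)$. If the
twisted pair lacks bottoms or tops, we are done. Otherwise its tops do
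not contain $S_2$, so $S_1$ and $S_2$ have exchanged roles. The object
$\Tw_SQ$ is non-zero and rigid of sign $\eps(S_1)$, and has no non-zero
morphisms to $\Tw_S\sF[-n]$. It is shorter than $Q$ because
$(v(Q),v(S)) < 0$. This completes the induction.
\end{proof}

Call an orthogonal pair {\em mixed} if there are objects $R_1$, $R_2$
of opposite signs with $R_i \in \sE$ and $R_i[-1] \in \sF$. (Such
objects are rigid without negative self-extensions, so they do have
signs.)

\begin{Lemma}
\label{lem:root}
Let $w(\sigma) = n$ be an integer. Suppose that $n \geq 2$, or that
$n = 1$ and the pair is mixed. Then
$Z(\delta) \in \BR e^{i\pi a(\sigma)}$ for some root $\delta$.
\end{Lemma}

\begin{proof}
Suppose not, and rotate so that $a = 0$. By Lemma \ref{lem:Mukai}, no
rigid object has a Harder--Narasimhan factor of integer phase. So
neither $a$ nor $b$ is attained. Take cohomology in the heart
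$\sP(0,1]$. There are non-zero objects
\[
  T = H^0E, \qquad G = H^{1-n}F
\]
with $E \in \sE$ and $F \in \sF$. Any such objects are rigid and lie in
$\sP(0,1)$. We claim that they always have opposite signs.

Choose $E' \in \sE$ such that $A = A_\sigma E'$ has phase less than
$\phi^-(G)$. Choose $F' \in \sF$ such that $B = (B_\sigma F')[1-n]$ has
phase greater than $\phi^+(T)$ and $\phi(A)$. Three applications of
Lemma \ref{lem:basic} give
\[
  \chi(A,G) \leq 0, \qquad \chi(A,B) \leq 0, \qquad \chi(T,B) \leq 0.
\]
So $\eps(G) = -\eps(A) = \eps(B) = -\eps(T)$, as claimed.

If $n \geq 2$, then $\Hom^1(T,G)$ is a subquotient of
$\Hom^{2-n}(E,F) = 0$ by Lemma \ref{lem:Ext1}. Hence
$\chi(T,G) \geq 0$, contradicting the claim.

If $n = 1$, then $v(R_i) = v(H^0R_i) - v(H^0(R_i[-1]))$. By the claim,
both $R_1$ and $R_2$ have the common sign of the objects $T$. This is
again a contradiction.
\end{proof}

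\begin{Lemma}
\label{lem:cross}
Under the assumptions of Lemma \ref{lem:root}, there are an
autoequivalence $\Phi$ and $\tau \in \Stab$ such that
$(\Phi\sE,\Phi\sF)$ has overlap less than $n$ at $\tau$.
\end{Lemma}

\begin{proof}
Normalise and rotate $\sigma$ so that $a = 0$ and $b = n$. By Lemma
\ref{lem:twist} we may assume that one of these values is not attained.
The two cases are dual, so say that $b$ is not attained. Then some
$F_0 \in \sF$ has $n - 1 < \phi^+_\sigma(F_0) < n$. Apply Lemma
\ref{lem:sign} to $F_0$. It shows that for small $\eta$, the objects
$A_\tau E$ have one and the same sign for all $\eta$-extremal $E$ and
all $\tau$ within distance $\eta$ of $\sigma$. Label this sign $1$.

Take the geodesic in a direction $m \in (0,1)$ for which all but
countably many $\sigma_s$ are generic. On a small interval $[0,s_0]$,
the function $a$ is increasing by Lemma \ref{lem:speed}, and we have
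$a < m$ and $w < n+1$. Suppose for a contradiction that $w \geq n$ on
this interval.

Where $w > n$, Remark \ref{rmk:extremal} shows that
$(B_{\sigma_s}F)[-n]$ has sign $-1$ for sufficiently extremal $F$. Its
phase is close to $0$, so $b$ decreases there, and hence so does $w$.
Since $w(\sigma_0) = n$, this forces $w = n$ on all of $[0,s_0]$.

Lemma \ref{lem:root} now applies for each $s$. As there are countably
many roots, there are a root $\delta$ and an uncountable set
$J \subseteq (0,s_0)$ such that, for $s \in J$, the stability condition
$\sigma_s$ is generic and $Z_s(\delta) \in \BR e^{i\pi a(\sigma_s)}$.
Choose $s_1 \in J$ which is an accumulation point of $J$, and put
\[
  a_1 = a(\sigma_{s_1}), \qquad
  \kappa = \tfrac1\pi\sin\pi(m - a_1) > 0.
\]
As $s \to s_1$ within $J$, the absolute value of the difference
quotient of $a$ at $s_1$ tends to
$\kappa\sqrt{1 + 2/|Z_{s_1}(\delta)|^2} > \kappa$. We will show that
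its upper limit is at most $\kappa$.

By genericity, all $\sigma_{s_1}$-stable spherical objects of phase
$a_1$ have the same Mukai vector, so they are isomorphic. By Lemma
\ref{lem:basic}, the values $a$ and $b$ are therefore not both attained
at $s_1$. Since $b = a + n$ along the geodesic, the two cases are
symmetric. Say that $a$ is not attained.

Fix $M \geq 1$. Let $\eta$ be small, let $E$ be $\eta$-extremal at
$\sigma_{s_1}$, and let $\sigma_s$ be generic with $s$ close to $s_1$.
Then $v(A_{\sigma_s}E)$ is a multiple of $v(S)$, where $S$ is a
$\sigma_s$-stable spherical quotient of $A_{\sigma_s}E$. We claim that
$|Z_s(S)| > M$. Otherwise the $\sigma_{s_1}$-stable factors of $S$ are
spherical objects with $|Z_{s_1}| \leq 2M$ and phases close to $a_1$.
Only finitely many roots satisfy this bound. So once $\eta$ and
$|s - s_1|$ are small enough in terms of $M$, all these phases equal
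$a_1$. But $\Hom(E,S) \neq 0$ then gives $\phi^-_{s_1}(E) \leq a_1$,
although $a$ is not attained. This proves the claim.

Hence $\lambda_s(A_{\sigma_s}E) \leq \sqrt{1 + 2/M^2}$ for almost all
$s$ near $s_1$, uniformly in $E$. Apply Lemma \ref{lem:speed} and
Remark \ref{rmk:extremal}, and let $\eta \to 0$ and then
$M \to \infty$. This bounds the upper limit by $\kappa$, which is the
desired contradiction.
\end{proof}

\begin{Proposition}
\label{pro:descent}
\begin{enumerate}
\item After applying an autoequivalence, each orthogonal pair has
$w(\sigma) \leq 1$ for some $\sigma \in \Stab$. For a mixed pair one
can achieve $w(\sigma) \leq 0$.
\item Let $R \neq 0$ be rigid with $\Hom^{<0}(R,R) = 0$. There are an
autoequivalence $\Phi$ and $(Z,\sP) \in \Stab$ with
$Z(N) \subseteq \BQ + i\BQ$ and $\Phi R \in \sP(0,1]$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) Alternate Lemmas \ref{lem:flow} and \ref{lem:cross}.

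(ii) Consider the orthogonal pair $(\{R\},\{R[-1]\})$, for which $a$
and $b$ are always attained. It is enough to reach $w < 0$. Indeed,
this says $\phi^+(R) - \phi^-(R) < 1$, and we can then rotate and
perturb $\sigma$.

Lemmas \ref{lem:flow} and \ref{lem:twist} lead to $w < 0$ unless we
arrive at $w = 0$ with \eqref{equ:star} false. In that case normalise
$\sigma$ with $a = b = 0$, label the signs so that $\eps(S_1) = 1$, and
take the geodesic in direction $\frac12$ for small $s > 0$. By
Proposition \ref{pro:facts}(vi), $A_{\sigma_s}R$ is a rigid quotient of
the bottom, so it has sign $1$. Likewise $B_{\sigma_s}(R[-1])$ is a
rigid subobject of the top, so it has sign $-1$. On $\sP_\sigma(0)$ we
have $\Im Z_s = \theta\sinh s$. Hence $b(\sigma_s) < 0 < a(\sigma_s)$.
\end{proof}

\section{t-structures and torsion classes}
\label{sec:t}

The first lemma uses the arguments of \cite[secs.\ 3, 4]{HJY}.

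\begin{Lemma}
\label{lem:heart}
There are no non-trivial co-t-structures in $\sT$. The heart of a
non-trivial t-structure contains a non-zero rigid object.
\end{Lemma}

\begin{proof}
An object $C$ in the co-heart of a co-t-structure has
$\Hom^2(C,C) = 0$, so $C = 0$ by Serre duality. If the heart or
co-heart is zero, then $\sU = \sU[1]$ by \cite[lem.\ 3.1]{HJY}. Serre
duality then gives $\sT = \sU \oplus \sV$. The structure is trivial
because $\sT$ is indecomposable \cite[sec.\ 3]{B1}.

Line bundles generate $\sT$ as a thick subcategory. So if the heart is
non-zero, then $H^jL \neq 0$ for some line bundle $L$ and some $j$.
This object is rigid by Lemma \ref{lem:Mukai}.
\end{proof}

In a noetherian abelian category, each class closed under quotients and
extensions is a torsion class. We use this without further mention.

\begin{Lemma}
\label{lem:tilts}
Let $(\sU_0,\sV_0)$ be a bounded t-structure with heart $\sA$, and let
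$(\sU,\sV)$ be a t-structure.
\begin{enumerate}
\item If $\sU_0[1] \subseteq \sU \subseteq \sU_0$, then $(\sU,\sV)$ is
obtained from $\sA$ by one tilt.
\item If $\sU_0[2] \subseteq \sU \subseteq \sU_0$ and $\sA$ is
noetherian, then it is obtained by two tilts.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) is \cite[lem.\ 1.1.2]{P}.

(ii) Take cohomology in $\sA$. For $E \in \sU_0$ and $F \in \sV$ we
have $\Hom(E[1],F) = \Hom(H^0E,H^{-1}F)$. So
$\sU_1 = \sU_0 \cap \sU[-1]$ is the tilt at the torsion class
$\{\, T \in \sA \mid \Hom(T,H^{-1}\sV) = 0 \,\}$. Clearly
$\sU_1[1] \subseteq \sU \subseteq \sU_1$, so (i) applies.
\end{proof}

\begin{Lemma}
\label{lem:aisle}
For each spherical object $S$ there is a t-structure with
$\sU = \langle\, S[i] \mid i \geq 0 \,\rangle$. Its heart is $\add S$.
\end{Lemma}

\begin{proof}
Given $C$ with $\Hom^*(S,C) \neq 0$, let $i$ be maximal with
$\Hom(S[i],C) \neq 0$. Since $S$ is spherical, the cone $C'$ of
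$\Hom(S[i],C) \otimes S[i] \to C$ satisfies $\Hom(S[j],C') = 0$ for
$j \geq i$. Repeat this as long as $i \geq 0$. After finitely many
steps, the octahedral axiom gives the required triangle. The heart is
$\langle S \rangle = \add S$.
\end{proof}

The last lemma adapts Ringel's iterated endotop construction \cite{R}
from modules of finite length. A brick is an object with endomorphism
ring $\BC$.

\begin{Lemma}
\label{lem:brick}
Let $\sA$ be a noetherian heart in $\sT$, and let $\sC$ be the torsion
class generated by an object $R \neq 0$.
\begin{enumerate}
\item The torsion class $\sC$ is generated by finitely many bricks
$B_i$ which are quotients of $R$, such that each non-zero morphism
$Y \to B_i$ with $Y \in \sC$ is an epimorphism with kernel in $\sC$.
\item If $R$ is a brick, then it is simple in the tilt of $\sA$ at
$\sC$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $\mathfrak{r}$ be the radical of $\End(R)$ and $\mathfrak{r}R$
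the sum of the images of its elements. Each
$\mathfrak{r}^jR/\mathfrak{r}^{j+1}R$ is a quotient of a sum of copies
of $R/\mathfrak{r}R$. As $\mathfrak{r}$ is nilpotent, $R/\mathfrak{r}R$
also generates $\sC$. Iterate. Since $\sA$ is noetherian, we reach a
quotient with semisimple endomorphism ring. It is a sum of copies of
bricks $B_i$ with no non-zero morphisms between different ones.

Each non-zero object of $\sC$ receives a non-zero morphism from some
$B_j$. Applying this to the image of $Y \to B_i$ shows that the image
is $B_i$. Let $K$ be the kernel. After dividing $Y$ by the torsion part
of $K$, we may assume that $K$ is torsion-free, and must show $K = 0$.
A non-zero morphism $B_j \to Y$ does not land in $K$, so its
composition with $Y \to B_i$ is invertible. Thus $K$ is a summand of
$Y \in \sC$, whence $K = 0$.

(ii) In the tilted heart, $\sC$ is a torsion-free class. So a non-zero
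subobject $Y$ of $R$ lies in $\sC$. By (i) there is a triangle
$K \to Y \to R$ with $K \in \sC$. It is a short exact sequence in the
tilted heart, so $K = 0$.
\end{proof}

\section{Proofs of the main results}
\label{sec:proof}

Let $(\sU,\sV)$ be a non-trivial t-structure in $\sT$ with heart $\sH$.
Let $\sE$ and $\sF$ be the classes of non-zero rigid objects in $\sU$
and $\sV$. They are non-empty by Lemma \ref{lem:heart}. Define $a$ and
$b$ as in Section \ref{sec:pairs}, but allow infinite values. By
Proposition \ref{pro:facts}(ii) and (iii), $b = \infty$ means that
objects of $\sF$ have cohomology sheaves in arbitrarily negative
degrees, and dually for $a = -\infty$. Neither condition is affected
by autoequivalences.

\subsection{Proof of Theorem A when $a$ and $b$ are finite}
\label{sub:bounded}

By Proposition \ref{pro:descent}(i), after applying an autoequivalence
there is a normalised $\sigma \in \Stab$ with
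\[
  \sE \subseteq \sP(\geq 0), \qquad \sF \subseteq \sP(\leq c),
\]
where $c = 1$. If $\sH$ contains rigid objects with
$\chi(R_1,R_2) < 0$, then the pair is mixed and we can take $c = 0$.
The autoequivalence is harmless, since it preserves $\Stab$ by
\cite[thm.\ 1.3]{BB}.

Let $C$ be semistable and spherical. Then $C_{\sU}$ and $C_{\sV}$ are
rigid. If $\phi(C) < 0$, then $C_{\sU} \to C$ is zero, so $C \in \sV$.
Similarly $C \in \sU$ if $\phi(C) > c$. We use these objects to bound
the phases of the non-rigid objects of $\sU$ and $\sV$.

Let $E \in \sU$ be any object such that $A = A_\sigma E$ has phase
$-u < 0$. Lemma \ref{lem:basic} gives $\chi(A,C) \leq 0$ for each
semistable spherical $C$ of phase $\gamma \in (-u,\min\{0,1-u\})$. By
Remark \ref{rmk:dense}, $|t_A| \leq \cos\pi(\gamma + u)$ for all
$\gamma$ in this interval. Hence
\begin{equation}
\label{equ:u}
  u \leq \tfrac12, \qquad |t_A| \leq \cos\pi u.
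\end{equation}
Dually, if $F \in \sV$ and $B = B_\sigma F$ has phase $c + u' > c$,
then
\begin{equation}
\label{equ:uprime}
  u' \leq \tfrac12, \qquad |t_B| \leq \cos\pi u'.
\end{equation}

Let $c = 1$, and suppose that $u$ and $u'$ can both be at least
$\frac13$. Lemma \ref{lem:basic} for $E$ and $F[-1]$ gives
$\chi(A,B[-1]) \leq 0$. By \eqref{equ:pairing} this reads
\[
  0 \leq \cos\pi(u + u') + t_At_B \leq -\tfrac12 + \tfrac14,
\]
which is false. So there are real numbers $\alpha$, $\beta$ with
\begin{equation}
\label{equ:width}
  \sU \subseteq \sP(\geq\alpha), \qquad
  \sV \subseteq \sP(\leq\beta), \qquad
  \beta - \alpha \leq 1 + \tfrac12 + \tfrac13 < 2.
\end{equation}
Rotate and perturb $\sigma$ so that $Z$ is rational,
$\sU \subseteq \sP(>0)$, and $\sV \subseteq \sP(\leq 2)$. The last
inclusion gives $\sP(>2) \subseteq \sU$. By Proposition
\ref{pro:facts}(v) and Lemma \ref{lem:tilts}(ii), the t-structure is
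obtained from the noetherian heart $\sP(0,1]$ by two tilts. In
particular it is bounded.

Now let $c = 0$. Then $\sU \subseteq \sP(\geq -\frac12)$ and
$\sV \subseteq \sP(\leq \frac12)$ by \eqref{equ:u} and
\eqref{equ:uprime}. If $\sU \subseteq \sP(> -\frac12)$, then Lemma
\ref{lem:tilts}(i) applies. Otherwise some $A$ as above has phase
$-\frac12$, and $t_A = 0$. Any $B$ as above would then satisfy
$\chi(A,B) > 0$ by \eqref{equ:pairing}, contradicting Lemma
\ref{lem:basic}. So $\sV \subseteq \sP(\leq 0)$ and
$\sP(>0) \subseteq \sU \subseteq \sP(>-1)$. Again one tilt suffices.

\subsection{Proof of Theorem A when $b = \infty$}

Let $\sW = \bigcup_i \sU[i]$. This is a thick subcategory of $\sT$. All
hearts used below are at finite distance from $\coh X$; that is, they
lie in a bounded range of cohomological degrees.

{\em Step 1: A constraint on signs.} Take cohomology in such a heart
$\sA$, and let $Y_1,\ldots,Y_r$ be non-zero objects of $\sW$. Let $T_i$
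be the non-zero cohomology object of $Y_i$ of highest degree. There is
$j$ with $\Hom^{\leq j}(Y_i,\sV) = 0$ for all $i$. As $b = \infty$, we
can choose $F \in \sF$ whose lowest non-zero cohomology object $G$ sits
in a degree as negative as we like. Then $G$ is rigid. By truncation
and by Lemma \ref{lem:Ext1}, respectively,
\[
  \Hom(T_i,G) = 0, \qquad
  \Hom^1(H^lY_i,G) = 0 \mbox{ for all } l.
\]
With Remark \ref{rmk:sign}, this has two consequences.

(a) If $Y_i$ is rigid, then all its non-zero cohomology objects have
sign $\eps(G)$.

(b) If $K \subseteq T_i$ satisfies $\Hom(K,G) = 0$, then
$\Hom^1(T_i/K,G) = 0$. So if $T_i/K$ is rigid and non-zero, it has sign
$\eps(G)$.

{\em Step 2: The heart $\sH$ contains a spherical object.} Choose a
non-zero rigid $R \in \sH$. By Proposition \ref{pro:descent}(ii), after
applying an autoequivalence to $R$ and the t-structure, $R$ lies in a
noetherian heart $\sA = \sP(0,1]$ with $Z$ rational. Among all
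autoequivalences which put $R$ in $\sA$, choose one which minimises
$\Im Z(R)$. If the minimum is positive, set $\ell = \Im Z$. If it is
zero, set $\ell = -\Re Z$ and minimise $\ell(R)$ as well. In either
case $\ell$ is additive, and takes discrete non-negative values on
subquotients of $R$.

Apply Lemma \ref{lem:brick}(i) to $R$. One of the bricks $B$ has
$\ell(B) > 0$, because $\sP(1)$ is a torsion class in $\sA$. Starting
from $R$, pass repeatedly to the kernel of a non-zero morphism to $B$.
Each step lowers $\ell$ by $\ell(B)$. We therefore reach a proper
subobject $K \subset R$ with $K \in \sC$ and $\Hom(K,B) = 0$, such that
$R/K$ is filtered by copies of $B$. By Lemma \ref{lem:Mukai}, $K$ and
$R/K$ are rigid. Hence $v(B)^2 < 0$, so the brick $B$ is spherical.
Writing $h_i = \dim\Hom^i(R,B)$, we obtain an exact sequence
\[
  0 \to K \to R \to B^{h_0} \to 0.
\]
If $K = 0$, then $B \in \sH$ as desired. Suppose that $K \neq 0$.

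Apply Step 1 to $R$. Since $K \in \sC$ we have $\Hom(K,G) = 0$, so (a)
and (b) give $\eps(B) = \eps(R)$. Next tilt $\sA$ at the torsion class
generated by $K$. In the tilted heart, $R$ has cohomology objects $K$
and $B^{h_0}[1]$, so (a) gives $\eps(K) = -\eps(B)$. Thus
\begin{equation}
\label{equ:h1}
  \chi(R,B) = h_0 - h_1 + h_2 > 0, \qquad
  \chi(K,B) = -h_0 - h_1 + h_2 < 0.
\end{equation}
The object $\Tw_B^{-1}R$ has $\sA$-cohomology $B^{h_2}$ in degree $-1$
and $L$ in degree $0$, and no other cohomology, where
\[
  0 \to B^{h_1} \to L \to K \to 0.
\]
If $h_2 = 0$, then $\Tw_B^{-1}R$ lies in $\sA$ and has Mukai vector
$v(R) - (h_0 - h_1)v(B)$. By \eqref{equ:h1}, this contradicts the
minimal choice of $R$. So $h_2 > 0$. Now (a), applied to $R$ and the
heart $\Tw_B\sA$, gives $\eps(L) = \eps(B)$. That is,
\begin{equation}
\label{equ:h2}
  \chi(L,B) = -h_0 + h_1 + h_2 > 0.
\end{equation}
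By \eqref{equ:h1} and \eqref{equ:h2} we have $|h_0 - h_2| < h_1$.

On the other hand, $\Hom(B^{h_0},R)$ embeds in $\End(R)$ and has
dimension $h_0h_2$. So \eqref{equ:CS} gives
\[
  (h_0 - h_1 + h_2)^2 \geq v(R)^2v(B)^2 = 4\dim\End(R) \geq 4h_0h_2.
\]
Hence $h_1 \leq (\sqrt{h_0} - \sqrt{h_2})^2 \leq |h_0 - h_2|$, a
contradiction. We conclude that $\sH \cap \sA$ contains a spherical
object $S$.

{\em Step 3: Each rigid $Y \in \sW$ lies in
$\langle\, S[i] \mid i \in \BZ \,\rangle$.} By Lemma
\ref{lem:brick}(ii), $S$ is simple in a tilt of $\sA$. Work in that
heart, and let $T$ be the highest non-zero cohomology object of $Y$.
After shifting, it sits in degree $0$.

The canonical morphism $T \to \Hom(T,S)^* \otimes S$ is an epimorphism.
Let $Y'$ be the fibre of the induced morphism
$Y \to \Hom(T,S)^* \otimes S$. Since $\Hom^1(S,S) = 0$, we have
$\Hom^{\leq 0}(Y',S) = 0$. So $Y'$ is rigid by Lemma \ref{lem:Mukai},
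and $Y' \in \sW$. By induction on the number of non-zero cohomology
objects, it suffices to show that $T' = H^0Y'$ is zero.

Suppose not. Let $Q$ be the cokernel of the monomorphism
$\Hom(S,T') \otimes S \to T'$. Since $\Hom(T',S) = 0$, we have
$Q \neq 0$ and $\Hom(Q,S) = 0$. Also $\Hom(S,Q) = 0$, so $Q$ is rigid
and $\chi(Q,S) \leq 0$. Thus $Q$ and $S$ have opposite signs. But Step
1, applied to $Y'$ and $S$, shows that both have sign $\eps(G)$. This
is a contradiction.

{\em Step 4: Conclusion.} Take cohomology in $\sH$. The subcategory
$\add S$ is closed under kernels, cokernels, and extensions in $\sH$.
So the objects which lie in a shift of $\sV$ and have all their
cohomology in $\add S$ form a thick subcategory of $\sT$.

The truncations $\tau^{\leq j}$ of a line bundle are rigid objects of
$\sW$. By Step 3, this thick subcategory therefore contains all line
bundles, so it is $\sT$. Hence each object of $\sU$ is a finite
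extension of objects $S[i]$ with $i \geq 0$. The t-structure is as in
Theorem A(ii).

\subsection{Proof of Theorem A when $a = -\infty$, and conclusion}

Let $D = \mathbf{R}\mathcal{H}om(-,\mathcal{O}_X)$. If $a = -\infty$,
then the t-structure $(D\sV,D\sU)$ has $b = \infty$. By the previous
case, $(\sU,\sV)$ is as in Theorem A(iii).

Conversely, tilts of bounded t-structures are bounded, and the
t-structures in (ii) and (iii) exist by Lemma \ref{lem:aisle} and its
dual. They have heart $\add S$. If one of them were bounded, or
belonged to both classes, then the shifts of $S$ would generate $\sT$
under extensions. This is impossible since $N$ has rank $3$. The
statement about co-t-structures is in Lemma \ref{lem:heart}.
\hfill $\Box$

\subsection{Proof of Corollary B}

If $d(\sigma,\tau) < \frac12$, then $\sP_\sigma(0,1]$ and
$\sP_\tau(0,1]$ are both tilts of $\sP_\sigma(-\frac12,\frac12]$ by
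Lemma \ref{lem:tilts}(i). As $\Stab$ is connected, Theorem A(i) gives
the first statement.

The inequality $\beta - \alpha < 2$ in \eqref{equ:width} survives small
changes of $\sigma$. By Proposition \ref{pro:facts}(iii), after an
autoequivalence we may assume that $\sigma$ is geometric with
$\sP(0,1]$ a tilt of $\coh X$. The phases of $\sH$ lie in an interval
of length less than $3$, so a shift of $\sH$ lies in $\sP(0,4]$. The
objects of $\sP(0,4]$ have cohomology sheaves in degrees
$-4,\ldots,0$. \hfill $\Box$

\subsection{Proof of Theorem C}

We need the following facts about an abelian surface. No non-zero
object is rigid, and semistable objects have $v^2 \geq 0$
\cite[sec.\ 15]{B3}. A simple semihomogeneous bundle $C$ has
$\dim\Hom^1(C,C) = 2$, and is stable for every $\sigma$
\cite[sec.\ 2]{FLZ}. Up to scalars, each vector $e^{\xi}$ with
$\xi \in \operatorname{NS}_{\BQ}$ is the Mukai vector of such a bundle.
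Call the shifts of these bundles {\em test objects}.

Serre duality makes $\dim\Hom^1(E,E)$ even for every $E$. So by Lemma
\ref{lem:Mukai}, each test object lies in $\sU$ or in $\sV$. Lemma
\ref{lem:basic} holds with the same proof.

Normalise $\sigma$ so that $v^2 = |Z(v)|^2 - |\nu(v)|^2$, where $\nu$
is the projection to the Euclidean space $\ker Z$. For semistable $A$,
put $n_A = \nu(A)/|Z(A)|$, so that $|n_A| \leq 1$. Formula
\eqref{equ:pairing} holds with $n_A \cdot n_C$ in place of $t_At_C$.
The pairs $(\phi(C),n_C)$ for test objects $C$ are dense in the product
of $\BR$ and the unit sphere.

It suffices to show $\phi^+(F) - \phi^-(E) \leq 1$ for all non-zero
$E \in \sU$ and $F \in \sV$. Suppose that this fails. Shifting $F$ down
and rotating $\sigma$, we may assume that $A = A_\sigma E$ has phase
$0$ and $B = (B_\sigma F)[-1]$ has phase $\beta \in (0,1]$. For a unit
vector $e$, define $p,q \in [0,1]$ by
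\[
  \cos\pi p = n_A \cdot e, \qquad \cos\pi q = n_B \cdot e.
\]
Let $C$ be a test object of phase $\gamma$ with $n_C = e$. If
$p < \gamma < 1$, then $\chi(A,C) > 0$. So $C \notin \sV$ by Lemma
\ref{lem:basic}, and hence $C \in \sU$. If
$\beta < \gamma < \beta + q$, then $\chi(C,B[1]) > 0$, so
$C \notin \sU$.

If $\beta = 1$, choose a test object $C$ with $p < \gamma < 1$ and
replace $E$ by $C$. So we may assume $\beta < 1$. If $n_A \neq n_B$,
take $e$ in the direction of $n_A - n_B$; then $p < q$. If
$n_A = n_B$, then Lemma \ref{lem:basic} gives $\chi(A,B) \leq 0$, so
$|n_A|^2 \leq \cos\pi\beta < 1$, and $0 < p = q < 1$ for any $e$. In
both cases the open intervals $(p,1)$ and $(\beta,\beta+q)$ meet. By
density, some test object satisfies both conditions, which is a
contradiction. \hfill $\Box$

\end{document}
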